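# Quantum droplets from the N-body Schrödinger operator: a derivation of the dipolar Gross–Pitaevskii functional with Lee–Huang–Yang term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study N bosons in ℝ³, without a trap, interacting through a short-range plus dipole–dipole potential in a weak-coupling limit. We prove that the ground state energy is given, uniformly in N, by the extended Gross–Pitaevskii functional with the predicted Lee–Huang–Yang coefficient. We show that self-bound droplets exist as eigenstates just above the critical mass of that functional, and that large systems form a liquid of the predicted density. We also prove the Lima–Pelster formula for the homogeneous dipolar gas in the same limit.

## 1. Introduction

Dipolar Bose gases form self-bound droplets where mean-field theory predicts collapse [14]. Following Petrov [11] and Lima–Pelster [8], this is explained by adding the Lee–Huang–Yang (LHY) term $\int|\psi|^5$ to the Gross–Pitaevskii functional [1]. That step is heuristic: the term is computed for a homogeneous gas, and is then used locally in a regime where the gas is unstable.

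The best previous rigorous results are the following.

- Luo–Stylianou [9] and Triay [17] take the extended functional as given. They prove that it has minimizers above a critical mass.
- Triay [16] derives the dipolar functional from the N-body problem, but without the LHY term, in a trap, and in the stable regime. See [13] for the current status of dipolar and sign-changing potentials.
- The LHY formula is known for homogeneous gases with repulsive short-range potentials, at weak coupling [5, 3] and in general [18, 4, 2]. Repulsive mixtures are treated in [10]. None of these systems binds.
- The closest precedent is Dyson's formula for the two-component charged gas [7, 15], which collapses instead of forming a liquid.

To my knowledge, neither the extended functional, nor the droplets, nor the dipolar LHY coefficient had been derived from a many-body Hamiltonian. We derive all three.

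### The model

Write $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$ and $\int_k=(2\pi)^{-3}\int dk$. Fix a radial Schwartz function $\chi$ with $0\le\chi\le1=\chi(0)$. Let
$$H_N=T+\sum_{i<j}V(x_i-x_j),\qquad T=-\sum_{j=1}^N\Delta_j,$$
$$\hat V(k)=8\pi\chi(Rk)\Big[a_0+a_{dd}\Big(\frac{3k_3^2}{|k|^2}-1\Big)\Big].$$
Let $E_N$ be the bottom of the spectrum on symmetric functions in $L^2(\mathbb R^{3N})$. If $\hat\chi$ has compact support, then outside a ball of radius $O(R)$ the potential is exactly $6a_{dd}(1-3x_3^2/|x|^2)|x|^{-3}$.

Define $a$, the scattering length to second Born order, by
$$8\pi a=8\pi a_0-\int_k\frac{\hat V(k)^2}{2|k|^2}.$$
We consider $\varepsilon\to0$ with
$$24\pi a_{dd}=\varepsilon,\qquad R=\varepsilon^d,\qquad 8\pi(a_0-a_{dd})=\varepsilon\delta,\quad\delta>0.$$
In the **droplet regime**, $\delta\in(0,1)$ is tuned so that $a=(1-6\varepsilon)a_{dd}$.

Put $Q_5(t)=\int_0^1(1-t+3ts^2)^{5/2}ds$. The extended Gross–Pitaevskii functional is
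$$\int|\nabla\psi|^2+4\pi\int_k\Big[a+a_{dd}\Big(\frac{3k_3^2}{|k|^2}-1\Big)\Big]\big|\widehat{|\psi|^2}\big|^2+\frac{512\sqrt\pi}{15}Q_5(1)\,a_{dd}^{5/2}\int|\psi|^5 .$$
Up to a factor 2, this is the functional of [9] with $p=5$. The LHY coefficient is evaluated at the instability threshold, as in [11]. Let $E^{\rm eGP}(N)$ be its infimum under $\int|\psi|^2=N$. Its critical mass is $N_c=\sup\{N>0:E^{\rm eGP}(N)=0\}$.

### Results

There is an absolute constant $d_0>0$ such that the following hold for each $d\in(0,d_0]$ and all sufficiently small $\varepsilon$. Constants depend only on $\chi$ and $d$, and in Theorem 3 also on $\delta$.

**Theorem 1 (derivation of the functional).** In the droplet regime, for every $N\ge1$,
$$|E_N-E^{\rm eGP}(N)|\le C\varepsilon^{d/20}\,\varepsilon N.$$

The next theorem shows that $\varepsilon N$ is the scale of the binding energy. Below, $\mathbb E$ denotes expectation over configurations $X=(x_1,\dots,x_N)$ with law $|\Psi|^2$. We write $\rho_X$ for the empirical density smoothed on the length $\varepsilon^{-7/16}$; it is defined in Section 3.

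**Theorem 2 (droplets).** In the droplet regime, $c\varepsilon^{-3}\le N_c\le\varepsilon^{-3}|\log\varepsilon|^{5/2}$, and the following hold.

**(a)** Let $\kappa=d/8000$. For every integer $N$ with $(1+\varepsilon^\kappa)N_c\le N\le\varepsilon^{-\kappa}N_c$, the energy $E_N<0$ is an isolated eigenvalue of $H_N$ with the centre of mass removed.

**(b)** For any $N=N(\varepsilon)\ge\varepsilon^{-3}|\log\varepsilon|^{5/2}$, we have $E_N/(\varepsilon N)\to-150\pi^4$. If $\Psi$ is normalized and $\langle\Psi,H_N\Psi\rangle\le E_N+o(\varepsilon N)$, then for every $t>0$
$$\frac1N\,\mathbb E\int\rho_X\,\mathbf 1\{|\rho_X/\rho_*-1|>t\}\to0,\qquad\text{where}\quad\rho_*a_{dd}^3=\frac{25\pi}{27648}\Big(1-\frac a{a_{dd}}\Big)^2.$$

Since $\hat V\ge0$, every product state $\psi^{\otimes N}$ has positive energy. The binding is therefore entirely due to correlations.

For the homogeneous gas we cancel the shape-dependent mean field by a background, as for jellium. Let $\rho_0=\rho\mathbf 1_Q$, where $Q$ is a cube of volume $N/\rho$. Let $E_N^{\rm bg}$ be the ground state energy of $H_N-\sum_j(V*\rho_0)(x_j)+\frac12\int\rho_0\,V*\rho_0$.

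**Theorem 3 (Lima–Pelster formula).** Fix $\delta>0$, so that $a_{dd}/a_0$ is any fixed number in $(0,1)$. Let $\rho=1/\varepsilon$. As $N\to\infty$, every limit point of $4\pi a_0\rho^2+E_N^{\rm bg}/|Q|$ equals
$$4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\,Q_5\Big(\frac{a_{dd}}a\Big)\sqrt{\rho a^3}\,\big(1+O(\varepsilon^d)\big)\Big).$$

**Scope.** The limit is of the weak-coupling type used in [5]. The gas parameter $\rho a^3$ tends to zero. The range $R$ is much smaller than the healing length, but larger than the interparticle distance. We do not treat $R\sim a$, and we do not prove condensation. Below $N_c$ we do not exclude bound states with binding energy $o(\varepsilon N)$.

**Method.** The lower bound uses the classical inequality $-\Delta\ge\operatorname{div}b-|b|^2$, with a field $b$ motivated by Jastrow wave functions. The new step is to let $b$ solve an operator Riccati equation whose coefficient is the density of the configuration itself. The fluctuating part of the interaction then cancels exactly. No box localization or condensation estimate is needed. The upper bound uses a Bogoliubov state, as in [15].

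## 2. The Bogoliubov energy of a density profile

Put
$$K=\varepsilon^{-d},\quad r=\varepsilon^{1/64},\quad m=\varepsilon N,\quad v_0(k)=\delta+\frac{k_3^2}{|k|^2},\quad v(k)=v_0(k)\chi(k/K),$$
so that $\hat V=\varepsilon v$.

We write $Y\preceq Y'$, or $Y=O_*(Y')$, if $|Y|\le CK^pY'$ with an absolute exponent $p$ **independent of $d$**. Only finitely many such estimates occur. We choose $d_0$ so small that $K^pr\le1/K$ in all of them.

The $L^2$ norm is $\|\cdot\|$, and $D=-i\nabla$. For a weight $h\ge0$ we put $\|\mu\|_h^2=\int_kh|\hat\mu|^2$. With $\nu=\varepsilon\sum_j\delta_{x_j}$, both Hamiltonians have the form
$$H_N(n_0)=T+\frac1{2\varepsilon}\|\nu-n_0\|_v^2-\frac m2\int_kv,\qquad n_0=0\ \text{ or }\ n_0=\mathbf 1_Q.\tag{1}$$

Choose a smooth radial cutoff $0\le\zeta\le1$ with $\|\zeta\|_{C^2}\preceq1$. We require it to be supported in $K^{-2}\le|k|\le2K^2$ and to equal 1 on $2K^{-2}\le|k|\le K^2$. Set
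$$\phi=\sqrt{v\zeta},\qquad\omega=\phi^2/|k|^2.$$
Then
$$\int_kv\le CK^3,\qquad\int_k(v-\phi^2)+\int_k\frac{v^2-\phi^4}{|k|^2}\le\frac CK.\tag{2}$$
Also $\|\nabla\phi\|_\infty\preceq1$, because $|\nabla g|^2\le2g\|\nabla^2g\|_\infty$ for $C^2$ functions $g\ge0$.

For $\lambda\ge0$ define
$$s(\lambda)=\frac1{1+\sqrt{1+2\lambda}},\qquad y(\lambda)=\frac\lambda2-\lambda s(\lambda)=\frac{(\sqrt{1+2\lambda}-1)^2}4.$$
The function $s$ satisfies
$$s+\lambda s^2=\frac12,\qquad s(\lambda)=\frac12\int_0^2\frac{d\pi(t)}{1+t\lambda},\tag{3}$$
where $d\pi(t)=\pi^{-1}\sqrt{(2-t)/t}\,dt$ is a probability measure. Finally, for $n\ge0$ let
$$B(n)=\int_k|k|^2y(n\omega),\qquad\Lambda(n)=n^2\int_k\frac{v^2}{4|k|^2}-B(n),\qquad\beta_\delta=\frac{2\sqrt2}{15\pi^2}\int_0^1(\delta+t^2)^{5/2}dt.$$

**Lemma 4.** We have $0\le B'(n)\preceq\min(1,n)$ and $\Lambda(0)=\Lambda'(0)=0$. The function $\Lambda''$ is nonnegative and nondecreasing, and
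$$|\Lambda(n)-\beta_\delta n^{5/2}|\le C(n^2+n^3)/K.$$

*Proof.* The first claim follows from $0\le y'(\lambda)\le\min(1,\lambda)$.

Put $z(\lambda)=\lambda^2/4-y(\lambda)$. Then $z''=\frac12(1-(1+2\lambda)^{-3/2})$, $0\le z\le\lambda^2/4$ and $0\le z'\le\lambda^2$. The formula
$$\Lambda(n)=n^2\int_k\frac{v^2-\phi^4}{4|k|^2}+\int_k|k|^2z(n\phi^2/|k|^2)$$
gives the claims about derivatives. Its first term is $O(n^2/K)$ by (2).

With $v_0$ in place of $\phi^2$, the second term is the standard LHY integral and equals $\beta_\delta n^{5/2}$. This replacement costs at most $Cn^2K^{-2}$ on $|k|\le2K^{-2}$. Elsewhere it costs at most $Cn^3\int_k|k|^{-4}\min(1,|k|^2/K^2)\le Cn^3/K$. ∎

Let $\mathfrak h$ be the space of real $L^2$ functions with Fourier support in $|k|\le2K^2$. On $\mathfrak h$ the operator $-\Delta$ has norm $\preceq1$. Define
$$A=\nabla(-\Delta)^{-1}\phi(D).$$
It maps scalar functions to vector fields, and its $L^2\to L^2$ and $L^2\to L^\infty$ norms are $\preceq1$. Moreover $A^*\nabla=\phi(D)$ and $A^*A=\omega(D)$.

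For $0\le g\in L^1\cap L^\infty$ set
$$\mathcal M_g=A^*gA,\qquad Z(g)=\operatorname{Tr}\big[-\Delta\,\mathcal M_g\,s(\mathcal M_g)\big].$$
The operator $\mathcal M_g\ge0$ acts in $\mathfrak h$. It satisfies $\operatorname{Tr}\mathcal M_g=\int_k\omega\int g$ and $\operatorname{Tr}[-\Delta\mathcal M_g]=\int_k\phi^2\int g$. The function $\lambda s(\lambda)=\frac12(\sqrt{1+2\lambda}-1)$ is operator monotone, so **$Z$ is nondecreasing in $g$**.

**Lemma 5 (local density approximation).** If $g\in L^1\cap H^1$ and $0\le g\le M$ with $M\ge1$, then
$$Z(g)=\frac12\int_k\phi^2\int g-\int B(g)+O_*\big(M\|g\|\,\|\nabla g\|\big).$$

*Proof.* For $\mu=1,2,3$ define $\psi_{x,\mu}\in\mathfrak h$ by $\langle\psi_{x,\mu},h\rangle=(Ah)_\mu(x)$. Then
$$Z(g)=\sum_\mu\int g(x)\,\langle-\Delta\psi_{x,\mu},\,s(\mathcal M_g)\psi_{x,\mu}\rangle\,dx.$$
If we replace $\mathcal M_g$ by the Fourier multiplier $g(x)\omega(D)$, with $x$ frozen, we get exactly the two main terms.

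Let $\Gamma_\lambda$ be the matrix convolution kernel of $A(1+\lambda\omega(D))^{-1}A^*$, and let $\Gamma=\sup_{0\le\lambda\le2M}|\Gamma_\lambda|$. By (3) and the resolvent identity, the error of the replacement is
$$\preceq\int g(x)\,\big\|(g-g(x))\,\Gamma(\cdot-x)\big\|\,dx\le\|g\|\,\|\nabla g\|\,\big\||z|\Gamma(z)\big\|.$$
The last step uses Cauchy–Schwarz and $\|g(\cdot+z)-g\|\le|z|\,\|\nabla g\|$.

We have $\hat\Gamma_\lambda=\frac{k\otimes k}{|k|^2}\frac{\omega}{1+\lambda\omega}$. Both $\nabla_k\hat\Gamma_\lambda$ and $\nabla_k\partial_\lambda\hat\Gamma_\lambda$ have $L^2$ norm $\preceq1$, uniformly in $\lambda\ge0$. Since $\Gamma\le|\Gamma_0|+\int_0^{2M}|\partial_\lambda\Gamma_\lambda|\,d\lambda$, Plancherel's identity gives $\||z|\Gamma\|\preceq M$. ∎

## 3. The lower bound

Let $G(x)=c\,e^{-\sqrt{1+|x|^2}}$ with $\int G=1$, and let $G_t=t^{-3}G(\cdot/t)$. Note that $|\nabla G_t|\le G_t/t$. Put $\ell=r^{-28}=\varepsilon^{-7/16}$. For each configuration $X$ define
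$$f=G_r*\nu,\qquad F=G_\ell*f,\qquad\rho_X=F/\varepsilon,\qquad n_X=\big(\sqrt{F+\varepsilon^2}-\varepsilon\big)^2.$$
Then
$$\int f=\int F=m,\qquad0\le F-n_X=2\varepsilon\sqrt{n_X},\qquad\|F-n_X\|^2\le4\varepsilon^2m.\tag{4}$$
Write $\mathcal T(n)=\varepsilon^{-1}\|\nabla\sqrt n\|^2$.

**Proposition 6.** Let $\Psi\in H^1(\mathbb R^{3N})$ be normalized and satisfy
$$\langle T\rangle+\varepsilon^{-1}\mathbb E\|\nu\|_{\phi^2}^2+\mathbb E\int_{k}\mathbf 1_{|k|\le1}|\hat\nu|^2\le K^4m.\tag{5}$$
Then $\mathbb E\|f\|^2\preceq r^{-6}m$, and
$$\langle T\rangle+\frac1{2\varepsilon}\mathbb E\|\nu\|_{\phi^2}^2-\frac m2\int_kv\ \ge\ \mathbb E\Big[\mathcal T(n_X)-\int B(n_X)\Big]-\frac{Cm}K.$$

*Proof.* **Step 1: a vector field inequality.** Let $w=w_X(x)$ be a real vector field that is $C^1$ in $X$, with $w$ and $\nabla_Xw$ bounded. All fields used below have this property. Write $G^j=G_r(\cdot-x_j)$ and $\partial_{j\mu}=\partial/\partial x_{j,\mu}$, and put $b_j=\int G^jw$.

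Expanding $\sum_j\|\nabla_j\Psi+b_j\Psi\|^2\ge0$ gives $\langle T\rangle\ge\mathbb E\sum_j(\operatorname{div}_jb_j-|b_j|^2)$. By Jensen's inequality, $|b_j|^2\le\int G^j|w|^2$. Hence
$$\langle T\rangle\ge\mathbb E\Big[-\frac1\varepsilon\int\big(w\cdot\nabla f+f|w|^2\big)+I(w)\Big],\qquad I(w)=\sum_{j,\mu}\int G^j\,\partial_{j\mu}w_\mu.\tag{6}$$

**Step 2: the macroscopic field.** Let $P$ be either $G_\ell$ or the Dirac mass at 0, and let $\theta>0$. Take $w=-\frac12P*\nabla\log(\theta+P*f)$. Jensen's inequality gives
$$-\int\big(w\cdot\nabla f+f|w|^2\big)\ge\big\|\nabla\sqrt{\theta+P*f}\big\|^2.\tag{7}$$
Integration by parts gives
$$I(w)=-\frac\varepsilon2\sum_j\int\frac{|\nabla (P*G^j)|^2}{\theta+P*f}\ge-\frac m{2\theta}\|\nabla(P*G_r)\|^2.\tag{8}$$

Let $w_0$ be this field for $P=G_\ell$ and $\theta=\varepsilon^2$. The right side of (7) is then $\varepsilon\mathcal T(n_X)$. Using $|\nabla F|\le F/\ell$, we get
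$$|w_0|\le\ell^{-1},\qquad|\operatorname{div}w_0|\le\ell^{-2},\qquad I(w_0)\ge-Cm\varepsilon^{-2}\ell^{-5}=-Cr^{12}m.$$

**Step 3: a priori bounds.** Put $\eta=\phi(D)f$ and $f^\flat=\min(f,r^{-16})$. Write $[h]=(m^{-1}\mathbb E\|h\|^2)^{1/2}$. We claim that
$$[\eta]\preceq r^{32},\qquad[f]\preceq r^{-3},\qquad[\nabla\sqrt{1+f}]\preceq r^{29},\qquad[\nabla f^\flat]\preceq r^{21}.\tag{9}$$

The first bound follows from $\|\eta\|\le\|\nu\|_{\phi^2}$ and (5).

For the second, fix a Schwartz probability density $\vartheta$ with Fourier support in the unit ball. Since $G(x-z)\ge e^{-|z|}G(x)$, we have $G_r\le r^{-3}G\le Cr^{-3}G*\vartheta$. Thus $\|f\|\le Cr^{-3}\|\vartheta*\nu\|$, and (5) applies.

For the third, use (6)–(8) with the Dirac mass and $\theta=1$. This gives $\mathbb E\|\nabla\sqrt{1+f}\|^2\le\varepsilon(\langle T\rangle+Cr^{-5}m)$.

The fourth follows from $|\nabla f^\flat|\le Cr^{-8}|\nabla\sqrt{1+f}|$. We also record that
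$$\int(f-f^\flat)\le r^{16}\|f\|^2.\tag{10}$$

**Step 4: the correlation field.** Put $S=s(\mathcal M_f)$ and $w_1=AS\eta$. The Riccati identity in (3) gives, for every configuration,
$$\int\big(w_1\cdot\nabla f+f|w_1|^2\big)=\langle\eta,(S+S\mathcal M_fS)\eta\rangle=\tfrac12\|\eta\|^2.\tag{11}$$
Since $S\ge0$, this also shows $\int f|w_1|^2\le\|\eta\|^2$.

To compute $I(w_1)$, let $\xi_{j\mu}=A^*(G^je_\mu)$. Then $\partial_{j\mu}\eta=-\varepsilon\Delta\xi_{j\mu}$, so
$$I(w_1)=\operatorname{Tr}[S(-\Delta)\mathcal M']+\sum_{j,\mu}\langle\xi_{j\mu},(\partial_{j\mu}S)\eta\rangle,\qquad\mathcal M'=\varepsilon\sum_{j,\mu}|\xi_{j\mu}\rangle\langle\xi_{j\mu}|.$$
Jensen's inequality gives $0\le\mathcal M'\le\mathcal M_f$. Moreover
$$\operatorname{Tr}(\mathcal M_f-\mathcal M')=m\int_k\omega\,(1-\hat G_r^2)\preceq r^2m.$$
So the first term of $I(w_1)$ is $Z(f)+O_*(r^2m)$.

Put $R_t=(1+t\mathcal M_f)^{-1}$. By (3) and $\partial_{j\mu}\mathcal M_f=-\varepsilon A^*(\partial_\mu G^j)A$, the second term equals
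$$\frac\varepsilon2\int t\,d\pi(t)\sum_{j,\mu}\int(\partial_\mu G^j)\,(AR_t\xi_{j\mu})\cdot(AR_t\eta).$$
Here $\|AR_t\xi_{j\mu}\|_\infty\preceq1$ and $\varepsilon\sum_j|\nabla G^j|\le f/r$. So this term is $O_*(r^{-1}\|f\|\,\|\eta\|)$. By (9),
$$\mathbb E\,I(w_1)=\mathbb E\,Z(f)+O_*(rm).\tag{12}$$

**Step 5: the two fields are almost orthogonal.** By Cauchy–Schwarz and (10),
$$\Big|\int(f-f^\flat)\,w_0\cdot w_1\Big|\le\ell^{-1}r^8\|f\|\,\|\eta\|.$$
Since $A^*=-\phi(D)(-\Delta)^{-1}\operatorname{div}$,
$$\Big|\int f^\flat w_0\cdot w_1\Big|\preceq\|\operatorname{div}(f^\flat w_0)\|\,\|\eta\|\le\big(\ell^{-1}\|\nabla f^\flat\|+\ell^{-2}\|f\|\big)\|\eta\|.$$
Hence (9) gives $\mathbb E|\int fw_0\cdot w_1|\preceq r^{65}m=\varepsilon rm$.

Now insert $w=w_0+w_1$ in (6). Step 2, (11) and (12) yield
$$\langle T\rangle+\frac1{2\varepsilon}\mathbb E\|\eta\|^2\ge\mathbb E\big[\mathcal T(n_X)+Z(f)\big]-O_*(rm).\tag{13}$$

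**Step 6: the local energy.** Use $Z(f)\ge Z(f^\flat)$ and apply Lemma 5 to $f^\flat$. The expected error is $\preceq r^{-16-3+21}m=r^2m$. With (10) and $B(f^\flat)\le B(f)$, we obtain
$$\mathbb E\,Z(f)\ge\frac m2\int_k\phi^2-\mathbb E\int B(f)-O_*(rm).$$

Lemma 4 implies
$$|B(f)-B(F)|\preceq\sqrt{f+F}\,\big|\sqrt{1+f}-\sqrt{1+F}\big|.$$
Put $h=\sqrt{1+f}$, so that $1+F=G_\ell*h^2$. The triangle inequality in $L^2(G_\ell\,dz)$ gives
$$\big\|h-\sqrt{G_\ell*h^2}\big\|^2\le\int G_\ell(z)\,\|h-h(\cdot-z)\|^2dz\le C\ell^2\|\nabla h\|^2.$$
Thus $\mathbb E\int|B(f)-B(F)|\preceq\ell r^{29}m=rm$.

Finally, $\int|B(F)-B(n_X)|\preceq\varepsilon m$ by (4). Insert these bounds in (13), and use (2) and $\|\eta\|\le\|\nu\|_{\phi^2}$. ∎

## 4. The upper bound

Let $E_N(n_0)$ be the ground state energy of (1).

**Proposition 7.** Let $N\ge\varepsilon^{-2}$ and $n=u^2$ with $0\le u\in H^1$. Suppose that
$$\int n\le m,\qquad n\le K,\qquad\|\nabla u\|^2+\|n-n_0\|_v^2\le K^4\varepsilon m.$$
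Then
$$E_N(n_0)\le\mathcal T(n)+\frac1{2\varepsilon}\|n-n_0\|_v^2-\int B(n)+\frac{Cm}K.$$

*Proof.* Put $\sigma=\varepsilon^{3/4}$, $\varphi=\sqrt{(1-\sigma)/\varepsilon}\;u$ and $\Omega=\sqrt{1+2\mathcal M_n}$. Define
$$\gamma=\tfrac14(\Omega+\Omega^{-1}-2),\qquad\alpha=\tfrac14(\Omega^{-1}-\Omega),\qquad\Xi=\gamma+\alpha=\tfrac12(\Omega^{-1}-1)\le0.$$
These operators are real and symmetric, and $\alpha^2=\gamma(1+\gamma)$. Each of $\gamma,|\alpha|,|\Xi|$ is at most $\mathcal M_n\le K\omega(D)$. Their trace norms and squared Hilbert–Schmidt norms are therefore $\preceq m$. The density $\rho_\gamma(x)=\gamma(x,x)$ satisfies $\|\rho_\gamma\|_\infty\preceq1$ and $\|\rho_\gamma\|^2\preceq m$.

Take the pure quasi-free state on Fock space with one-body matrix $\gamma$ and pairing matrix $\alpha$, and displace it by the Weyl operator of $\varphi$. By Wick's rule, its energy is
$$\begin{aligned}\mathsf E={}&\|\nabla\varphi\|^2+\frac1{2\varepsilon}\|\varepsilon(\varphi^2+\rho_\gamma)-n_0\|_v^2+\operatorname{Tr}[-\Delta\gamma]+(1-\sigma)\operatorname{Tr}[u\,v(D)\,u\,\Xi]\\&+\frac12\iint V(x-x')\big(\gamma(x,x')^2+\alpha(x,x')^2\big)\,dx\,dx'.\end{aligned}$$

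The first term is at most $\mathcal T(n)$. The last is $O_*(\varepsilon m)$, because $\|V\|_\infty\preceq\varepsilon$. Since $\|\varepsilon(\varphi^2+\rho_\gamma)-n\|\preceq\sigma\sqrt m$, the second equals $\frac1{2\varepsilon}\|n-n_0\|_v^2+O_*(\varepsilon^{1/4}m)$.

In the fourth term, dropping $\sigma$ costs $O_*(\sigma m)$. Replacing $v$ by $\phi^2$ can only increase it, because $\Xi\le0$. Next,
$$u\,\phi^2(D)\,u-(-\Delta)\mathcal M_n=[u,\phi^2(D)]\,u+(-\Delta)A^*[A,n].$$
The kernel of a commutator gives $\|[h(D),g]\|_{HS}\le C\|\nabla h\|\,\|\nabla g\|$. So the operator above has Hilbert–Schmidt norm $\preceq\|\nabla u\|\preceq\sqrt{\varepsilon m}$. Its trace against $\Xi$ is $O_*(\sqrt\varepsilon\,m)$.

Direct calculation gives $\gamma+\mathcal M_n\Xi=-\frac14(\Omega-1)^2=-y(\mathcal M_n)$. By Lemma 5,
$$\operatorname{Tr}[-\Delta\,y(\mathcal M_n)]=\frac12\int_k\phi^2\int n-Z(n)=\int B(n)+O_*(\sqrt\varepsilon\,m).$$
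So $\mathsf E$ obeys the claimed bound, and $\mathsf E=O_*(m)$.

It remains to fix the particle number $\mathcal N$. Its mean is $\|\varphi\|^2+\operatorname{Tr}\gamma\le(1-\sigma/2)N$. Its variance is $\langle\varphi,\Omega^{-1}\varphi\rangle+2\operatorname{Tr}\alpha^2\le2N$. By Chebyshev's inequality, the probability $p$ of $\{\mathcal N>N\}$ is at most $8\sqrt\varepsilon$. Hence $\langle\mathcal N\mathbf 1_{\mathcal N>N}\rangle\le C\varepsilon^{1/4}N$.

The energies $E_l(n_0)$ are nonincreasing in $l$, since a particle can be sent to infinity. By (1), $E_l(n_0)\ge-CK^3\varepsilon l$. Therefore $\mathsf E\ge(1-p)E_N(n_0)-CK^3\varepsilon^{1/4}m$, which completes the proof. ∎

## 5. Proof of Theorem 3

Here $n_0=\mathbf 1_Q$ and $|Q|=m$. We let $m\to\infty$ at fixed $\varepsilon$.

Proposition 7 with $u(x)=\min(1,\operatorname{dist}(x,Q^c))$ gives $E_N^{\rm bg}/m\le-B(1)+C/K+o(1)$.

Conversely, let $\langle H_N(n_0)\rangle\le m$. By (1),
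$$\langle T\rangle+\varepsilon^{-1}\mathbb E\|\nu-n_0\|_v^2\le CK^3m.$$
Since $\phi$ vanishes near 0, we have $\|n_0\|_{\phi^2}^2=o(m)$. Also $v\ge\delta/2$ on $|k|\le1$. Hence (5) holds, and $\mathbb E\|\nu-n_0\|_v^2\ge\mathbb E\|\nu\|_{\phi^2}^2-o(m)$. Proposition 6 gives
$$\langle H_N(n_0)\rangle\ge-\mathbb E\int B(n_X)-Cm/K-o(m).$$

Splitting frequencies at $|k|=1$, we get
$$\|F-G_\ell*G_r*n_0\|^2\le C\|\nu-n_0\|_v^2+C\ell^{-4}(\|f\|^2+m).$$
Also $\|G_\ell*G_r*n_0-n_0\|^2=o(m)$. With (4), it follows that $\mathbb E\|n_X-n_0\|^2\preceq\varepsilon m$ for large $m$. By Lemma 4, $|B(n_X)-B(n_0)|\preceq\sqrt{n_X+n_0}\,|n_X-n_0|$. So $\mathbb E\int B(n_X)=mB(1)+O_*(\sqrt\varepsilon\,m)$.

Every limit point of $E_N^{\rm bg}/m$ is therefore
$$-B(1)+O(1/K)=4\pi(a-a_0)\rho^2+\beta_\delta+O(1/K),$$
again by Lemma 4. Finally,
$$\beta_\delta=\frac{512\sqrt\pi}{15}(\rho a_0)^{5/2}Q_5(a_{dd}/a_0),\qquad a/a_0=1+O(\varepsilon K).\qquad∎$$

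## 6. Proof of Theorem 1

From now on we are in the droplet regime. The condition $a=(1-6\varepsilon)a_{dd}$ reads
$$\frac\delta{2\varepsilon}=\int_k\frac{v^2}{4|k|^2}-1.\tag{14}$$
The integral equals $c_\chi K(\delta^2+\frac23\delta+\frac15)$ with $c_\chi>0$. So (14) has exactly one solution in $(0,1)$, and it satisfies $c\varepsilon K\le\delta\le C\varepsilon K$.

Define
$$\mathcal D(n)=\frac1{2\varepsilon}\int_k\frac{k_3^2}{|k|^2}|\hat n|^2,\qquad W_0(n)=-n^2+\beta_0n^{5/2},\qquad W(n)=-n^2+\Lambda(n),$$
$$\mathcal E=\mathcal T+\mathcal D+\int W_0,\qquad\mathcal F=\mathcal T+\mathcal D+\int W.$$
By (14), $\mathcal F(n)=\mathcal T(n)+\frac1{2\varepsilon}\|n\|_{v_0}^2-\int B(n)$.

In the extended functional it suffices to take $\psi\ge0$. The substitution $n=\varepsilon\psi^2$ then gives
$$E^{\rm eGP}(N)=m\,e(m),\qquad e(m):=m^{-1}\inf\Big\{\mathcal E(n):\int n=m\Big\}.$$
Since $\beta_0=\sqrt2/(45\pi^2)$, the function $W_0(n)/n$ has its unique minimum $e_*=-150\pi^4$ at $n_*=450\pi^4=\varepsilon\rho_*$.

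Lemma 4 gives
$$|W(n)-W_0(n)|\le C(n^2+n^3)/K.\tag{15}$$
Fix $n_1$ with $W_0(n_1)>0$, so that also $W(n_1)>0$. For $P\in\{W_0,W\}$ we have $P(0)=P'(0)=0$, and $P''\ge-2$ is nondecreasing. Hence $P\ge0$ and $P''\ge0$ on $[n_1,\infty)$. In particular,
$$W(n)\ge(e_*-C/K)\,n\quad\text{for all }n\ge0.\tag{16}$$

**Lemma 8.** If $\langle H_N\rangle\le m$, then $\langle H_N\rangle\ge\mathbb E\,\mathcal F(n_X)-Cm/K$.

*Proof.* By (1), $\langle T\rangle+\varepsilon^{-1}\mathbb E\|\nu\|_v^2\le CK^3m$. Since $v\ge\varepsilon$ on $|k|\le1$, condition (5) holds.

On $|k|\le K^{-2}$ we have $\phi=0$ and $v_0\le(1+C|k|^2)v$. Together with $|\hat G(p)|\le\min(1,C|p|^{-2})$, this gives
$$\|F\|_{v_0}^2\le(1+C\ell^{-2})\|\nu\|_{v-\phi^2}^2+CK^8\ell^{-4}\|f\|^2.$$
By (4) and (9), it follows that $\mathbb E\|n_X\|_{v_0}^2\le\mathbb E\|\nu\|_{v-\phi^2}^2+O_*(\varepsilon rm)$. Combine this with Proposition 6. ∎

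**Lemma 9.**

**(i)** The function $e$ is nonincreasing, and $e_*\le e\le0$. If $\int n=m<m'$, then
$$m\,e(m')\le\mathcal E(n)-\big(1-(m/m')^{2/3}\big)\mathcal T(n).$$

**(ii)** If $\int n=m$ and $\mathcal E(n)<0$, then $\mathcal T(n)\ge cm(\varepsilon^2m)^{-2}$.

**(iii)** Let $\varepsilon\le t\le|\log\varepsilon|^{-1/2}$ and $m\ge\varepsilon^{-2}t^{-5}$. There is $n\le n_*$ with $\int n=m$ and $\mathcal E(n)\le(e_*+Ct)m$.

**(iv)** Let $t>0$, and let $\varpi_t$ be the Gaussian with $\hat\varpi_t(k)=\exp(-t^2|k|^2/\varepsilon-t^4k_3^2/\varepsilon^2)$. If $\int n\le m$, then $\tilde n=\varpi_t*n$ satisfies $\tilde n\le C\varepsilon^2mt^{-4}$. For both $\mathcal G=\mathcal E$ and $\mathcal G=\mathcal F$,
$$\mathcal G(\tilde n)\le\mathcal G(n)+Ct\sqrt{m\,(\mathcal T(n)+\mathcal D(n))}.$$

*Proof.* (i) Under $n\mapsto n(\cdot/\lambda)$, the term $\mathcal T$ is multiplied by $\lambda$. The mass and all other terms are multiplied by $\lambda^3$. This gives the inequality and the monotonicity. Spreading $n$ out at fixed mass gives $e\le0$, and $W_0(n)\ge e_*n$ gives $e\ge e_*$.

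(ii) Write $n=u^2$ and $k=(k_\perp,k_3)$. Then
$$\int n^2-\mathcal D(n)\le\int_k\mathbf 1_{|k_3|\le2\sqrt\varepsilon|k_\perp|}|\hat n|^2\le C\sqrt\varepsilon\Big(\int\|n(\cdot,x_3)\|_{\dot H^{1/2}(\mathbb R^2)}\,dx_3\Big)^2.$$
For the second step, bound $|\hat n(k)|$ by the $x_3$-integral of the modulus of the transverse Fourier transform. Then integrate in $k_3$ and use Minkowski's inequality.

On $\mathbb R^2$, Sobolev's inequalities give
$$\|u^2\|_{\dot H^{1/2}}\le C\|\nabla(u^2)\|_{4/3}\le C\|u\|_2^{1/2}\|\nabla u\|_2^{3/2}.$$
By Hölder's inequality in $x_3$, we obtain
$$\int n^2-\mathcal D(n)\le C\sqrt\varepsilon\,\|u\|\,\|\nabla u\|^3=C\varepsilon^2m^{1/2}\mathcal T(n)^{3/2}.$$
If $\mathcal E(n)<0$, the left side exceeds $\mathcal T(n)$, and (ii) follows.

(iii) Let $b(z)=\min\{1,(1-|z|)_+/t\}^2$ and $\lambda=t^2\sqrt\varepsilon$. Take
$$n(x)=n_*\,b(x_1/L)\,b(x_2/L)\,b(\lambda x_3/L),$$
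with $L$ fixed by $\int n=m$. Then $L\ge c/(t\sqrt\varepsilon)$. Hence $\mathcal T(n)\le Cm/(\varepsilon L^2t)\le Ctm$. Also $\int W_0(n)\le(e_*+Ct)m$. Using $|\hat b|\le2$ and $\|b'\|^2\le C/t$, we get
$$\mathcal D(n)\le\frac{Cm\lambda^2}\varepsilon\int_{\mathbb R}p^2\log\Big(2+\frac1{\lambda|p|}\Big)|\hat b(p)|^2dp\le Cmt^3|\log\lambda|\le Ctm.$$

(iv) The pointwise bound follows from $\|\varpi_t\|_\infty\le C\varepsilon^2t^{-4}$. The functionals $\mathcal T$ and $\mathcal D$ are convex and translation invariant, so convolution does not increase them.

For $P\in\{W_0,W\}$, define $h$ by $h''=\max(-P'',0)$ and $h(0)=h'(0)=0$. Then $P+h$ is convex and $0\le h'(n)\le C\min(1,n)$. By Jensen's inequality, it remains to bound $|\int h(n)-\int h(\tilde n)|$.

Let $n'=e^{t^2\Delta/\varepsilon}n$. Then
$$\|n-n'\|_1\le Ct\varepsilon^{-1/2}\|\nabla n\|_1\le Ct\sqrt{m\mathcal T(n)},$$
$$\|n'-\tilde n\|^2\le\int_ke^{-2t^2|k|^2/\varepsilon}\,\frac{t^4k_3^2}{\varepsilon^2}\,|\hat n|^2\le2t^2\mathcal D(n).$$
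Use $h'\le C$ for the first difference and $h'(n)\le C\sqrt n$ for the second. ∎

**Proof of Theorem 1.** Put $\tau=K^{-1/20}=\varepsilon^{d/20}$ and $m_c=\varepsilon N_c$.

If $\mathcal E(n)<0$, then $\mathcal T(n)\le|e_*|m$. So Lemma 9(ii) and (iii) give
$$c\varepsilon^{-2}\le m_c\le\varepsilon^{-2}|\log\varepsilon|^{5/2}.\tag{17}$$
These are the bounds on $N_c$ in Theorem 2. (The lower bound shows that the numerically obtained upper bound of order $(a_{dd}/a-1)^{-5/2}$ in reference [17] cannot hold as $a\uparrow a_{dd}$.)

We will use two facts about densities of mass at most $m$.

- By (16), if $\mathcal E(n)\le m$ or $\mathcal F(n)\le m$, then $\mathcal T(n)+\mathcal D(n)\le Cm$.
- If $m\le\varepsilon^{-2}\tau^{-5}$, then $\tilde n=\varpi_\tau*n\le C\tau^{-9}\le K$. By (15), $|\mathcal F(\tilde n)-\mathcal E(\tilde n)|\le C\tau^{-18}m/K\le C\tau m$.

*Lower bound.* Since $E_N\le0$, Lemma 8 reduces the claim to
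$$\mathcal F(n)\ge m\,e(m)-C\tau m\quad\text{whenever }\int n\le m.$$
We may assume $\mathcal F(n)\le0$. If $m\ge\varepsilon^{-2}\tau^{-5}$, the claim follows from (16) and Lemma 9(iii). Otherwise, Lemma 9(iv) and (i) give
$$\mathcal F(n)\ge\mathcal F(\tilde n)-C\tau m\ge\mathcal E(\tilde n)-C\tau m\ge m\,e(m)-C\tau m.$$

*Upper bound.* If $m<m_c$, then $E_N\le0=m\,e(m)$. Otherwise $N\ge\varepsilon^{-2}$ by (17).

If $m\ge\varepsilon^{-2}\tau^{-5}$, take $n$ from Lemma 9(iii) with $t=\tau$. If not, take an almost-minimizer of $\mathcal E$ and convolve it with $\varpi_\tau$. In both cases
$$\int n=m,\qquad n\le K,\qquad\mathcal T(n)+\mathcal D(n)\le Cm,\qquad\mathcal F(n)\le m\,e(m)+C\tau m.$$
Since $\|n\|_v^2\le2\varepsilon\mathcal D(n)+\delta Km$, Proposition 7 applies with $n_0=0$. As $v\le v_0$, it gives $E_N\le\mathcal F(n)+Cm/K$. ∎

## 7. Proof of Theorem 2

### Part (b)

Theorem 1 and Lemma 9(i) and (iii) give $E_N/m\to e_*$.

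By (4), (15) and the positivity of $W$ on $[n_1,\infty)$, we have pointwise
$$W(n_X)\ge\min(W_0(F),0)-CF/K\ge(e_*-C/K)F+c_tF\,\mathbf 1\{|F/n_*-1|>t\},$$
with $c_t>0$. Integrate this, use $\int F=m$, and apply Lemma 8. ∎

### Part (a)

We use two standard facts about bounded pair potentials that vanish at infinity.

- The bosonic ground state energy equals the infimum over all wave functions, without symmetry [6].
- After removing the centre of mass, the essential spectrum starts at $\min_{1\le l\le N/2}(E_{N-l}+E_l)$. This is the HVZ theorem [12, Theorem XIII.17].

It therefore suffices to exclude
$$E_N=E_{N-l}+E_l\quad\text{for some }1\le l\le N/2.\tag{18}$$
We show first that $l$ must be small, and then that the dipolar field of the large cluster binds the other $l$ particles.

Put $q=\tau^{-1/200}=\varepsilon^{-2\kappa}$. By (17), the hypothesis implies $(1+q^{-1})m_c\le m\le q\varepsilon^{-2}$.

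**Step 1: $l$ is small.** Apply Lemma 9(i) and (ii) to almost-minimizers of mass $m_1$, and let $m_1\downarrow\max(m_c,m/2)$. This gives
$$e(m)\le e(m/2)-cq^{-3}\le-cq^{-3}.$$
Assume (18). Theorem 1 and the monotonicity of $e$ give $\varepsilon l\,(e(m/2)-e(m))\le C\tau m$. Hence
$$\varepsilon^3l\le C\tau q^4=Cq^{-196}.\tag{19}$$
In particular $l<N_c$. With $N'=N-l$, Theorem 1 and (18) now give
$$E_l\ge-Cq^{-200}\varepsilon l,\qquad E_{N'}\le-cq^{-3}m.\tag{20}$$

**Step 2: the large cluster is concentrated.** Let $\Psi$ be a real, symmetric, normalized $N'$-particle state with energy at most $E_{N'}/2$. Lemma 8 gives $\mathbb E\mathcal F(n_X)\le-cq^{-3}m$. By (16), $\mathbb E(\mathcal T+\mathcal D)(n_X)\le Cm$.

Apply Lemma 9(iv) with $t=c'q^{-3}$ and $c'$ small. Since $\mathcal F(\tilde n)\ge-\|\tilde n\|^2$ and $0\le n_X\le G_\ell*G_r*\nu$, we obtain
$$cq^{-3}m\le\mathbb E\|\varpi_t*\nu\|^2=\varepsilon^2N'\,\mathbb E\sum_j(\varpi_t*\varpi_t)(x_1-x_j).$$
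Let $g>0$ be the Gaussian with $\widehat{g^2}(k)=e^{-|k|^2/\varepsilon^2}$. Comparing Gaussians gives $\varpi_t*\varpi_t\le C\varepsilon^{-1}t^{-4}g^2$. Therefore $\mathbb E\sum_jg^2(x_1-x_j)\ge cq^{-15}$.

Define
$$\Sigma(p)=\frac{\varepsilon^3e^{-|p|^2}}{N'}\,\mathbb E\Big|\sum_je^{i\varepsilon p\cdot x_j}\Big|^2.$$
By symmetry of $\Psi$, we have $\int_p\Sigma=\mathbb E\sum_jg^2(x_1-x_j)$. Thus
$$0\le\Sigma(p)\le q\,e^{-|p|^2},\qquad\int_p\Sigma\ge cq^{-15}.\tag{21}$$

**Step 3: its potential has a well.** Let
$$U(z)=\varepsilon^{-1}\,\mathbb E\sum_j(V*g^2)(z/\varepsilon+x_1-x_j)=\int_pe^{ip\cdot z}\,v(\varepsilon p)\,\Sigma(p).$$
By (21), for small $c''$ the set $\{|p_3|\le c''q^{-16}|p|\}\cup\{|p|\ge1/\varepsilon\}$ carries at most half of $\int_p\Sigma$. Hence $U(0)\ge cq^{-47}$. Also $|\nabla U|\le Cq$. So $U\ge cq^{-47}$ on an interval of the third axis of length $cq^{-48}$ around 0.

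Now take $L=q^{97}$. Using $v(\varepsilon p)\le\delta+|p_3|/|p_\perp|$ and (21), we get
$$\int_{\mathbb R}U(0,0,z_3)\,e^{-z_3^2/L^2}dz_3=\sqrt\pi L\int_pv(\varepsilon p)\Sigma(p)\,e^{-L^2p_3^2/4}\le Cq\,(\delta+L^{-1})\le Cq^{-96}.$$
The interval around 0 contributes at least $cq^{-95}$ to this integral. So the rest contributes at most $-cq^{-95}$. There is therefore a point $z$ with $U(z)\le-cq^{-95}/L=-cq^{-192}$.

**Step 4: the well binds.** Consider the normalized trial function
$$\Psi(x_1,\dots,x_{N'})\prod_{i=N'+1}^Ng(x_i-x_1-z/\varepsilon).$$
All cross terms in its kinetic energy vanish, because $\int g\nabla g=0$. The additional kinetic energy is $2l\|\nabla g\|^2\le C\varepsilon^2l$. The interaction between the two groups is $\varepsilon l\,U(z)$. The interaction within the second group is at most $C\varepsilon^4l^2$. By (19),
$$E_N\le\langle\Psi,H_{N'}\Psi\rangle-cq^{-192}\varepsilon l.$$
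The constant does not depend on $\Psi$. Taking the infimum over $\Psi$ and using (20), we get $E_N<E_{N'}+E_l$. This contradicts (18). ∎
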